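\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{intheorem}{Theorem}

\title{Double ramification relations and the exact range of the Miller--Morita--Mumford classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
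\maketitle

\begin{abstract}
Let $\Gamma_g^1$ be the mapping class group of a surface of genus $g$ with one boundary component. Miller and Morita showed that $\kappa_d\in H^{2d}(\Gamma_g^1;\Q)$ is nonzero when $g$ is large. We prove that it is nonzero if and only if $g\geq 2d+1$. More generally, for $d+2\leq g\leq 2d+1$ the largest power of $\psi$ dividing $\kappa_d$ on $\M_{g,1}$ is $\psi^{2d+1-g}$, both in the Chow ring and in cohomology. This proves a divisibility observed by Pixton in his disproof of Faber's Gorenstein conjecture, and shows that it is optimal. The relations we use are coefficients of the polynomial double ramification relations.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\M_{g,1}$ be the moduli space of smooth complex curves of genus $g$ with one marking, and let $\psi$ be the cotangent class at the marking. The bundle of nonzero tangent vectors at the marking is a classifying space for the mapping class group $\Gamma_g^1$. By the Gysin sequence, a rational cohomology class on $\M_{g,1}$ vanishes on $\Gamma_g^1$ exactly when it is divisible by $\psi$.

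The basic characteristic classes of surface bundles are the \emph{Miller--Morita--Mumford classes}
\[
\kappa_d\in H^{2d}(\Gamma_g^1;\Q).
\]
Miller \cite{Miller} and Morita \cite{Morita87} proved that they are algebraically independent in the limit $g\to\infty$. By homological stability \cite{Harer,Boldsen} it follows that $\kappa_d\neq0$ for $g\geq3d+1$. In the other direction, Looijenga \cite{Looijenga} proved that $\kappa_d$ vanishes for $g\leq d+1$, already on $\M_g$. For closed surfaces his bound is sharp \cite{Faber}. For surfaces with boundary these results leave open the range $d+2\leq g\leq 3d$. We determine the first genus in which $\kappa_d$ appears.

\begin{intheorem}[Theorem~\ref{thm:range}]
\label{inthm:range}
Let $d,g\geq1$. The class $\kappa_d\in H^{2d}(\Gamma_g^1;\Q)$ is nonzero if and only if $g\geq2d+1$.
\end{intheorem}

The divisibility of $\kappa_d$ by higher powers of $\psi$ has recently come up in the study of the tautological ring of $\M_g$. Pixton \cite{Pixton25} disproved Faber's Gorenstein conjecture by a computer search for multiples of $\lambda_g\lambda_{g-2}$ that vanish on the boundary of $\Mbar_{25}$. He observed for $m\leq12$ that $\kappa_m$ is divisible by $\psi^i$ on $\M_{2m+1-i,1}$ for $1\leq i\leq m$, which yields such a class in genus $2m+1$. He asked whether this holds for every $m$ \cite[Section~4, part (a) of the second question]{Pixton25}. We show that it does, and that the exponent is exact whenever Looijenga's theorem does not make $\kappa_m$ vanish.

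\begin{intheorem}[Theorem~\ref{thm:order}]
\label{inthm:order}
Let $d+2\leq g\leq2d+1$. Then $\kappa_d$ is divisible by $\psi^{2d+1-g}$ in the tautological Chow ring of $\M_{g,1}$. It is not divisible by $\psi^{2d+2-g}$, even in $H^*(\M_{g,1};\Q)$.
\end{intheorem}

As consequences, we obtain Pixton's classes vanishing on the boundary in every odd genus (Corollary~\ref{cor:boundary}), and the linear independence on $\Gamma_g^1$ of all monomials $\kappa_{d_1}\cdots\kappa_{d_\ell}$ with $\sum(2d_j+1)\leq g$ (Corollary~\ref{cor:independent}).

Theorem~\ref{inthm:order} concerns the degrees $d\geq(g-1)/2$. This is the range in which the Gorenstein property is known to fail, and it lies beyond the range $5d<2g$ in which completeness of the Faber--Zagier relations has been reported for all $g$ \cite[Section~4.2]{Kong}. We do not settle the completeness conjecture, nor parts (b) and (c) of Pixton's question.

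Our starting point is the polynomiality of the double ramification cycle $\DR_g(A)$ in $A$ \cite{PixtonDR,Spelier}, and of the double ramification relations in degrees above $g$ \cite{CJ}. We only need smooth curves, where the polynomials are powers of the theta divisor \cite{Hain,GZ}. Their coefficients were used to produce tautological relations by Morita \cite{Morita89} and Randal-Williams \cite{RW}, and related methods appear in \cite{Yin}. We assemble all the coefficients in a single identity for formal Gaussian integrals, depending on an arbitrary potential $W$. Each half of Theorem~\ref{inthm:order} comes from one family of potentials. The summation over diagonals is in the style of \cite{PP}, and the series attached to our second family is the $4$-spin series of \cite{PPZ}. A vanishing at half the genus for tautological cycles on a single Jacobian was found by Polishchuk \cite{Polishchuk}.

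Section~\ref{sec:definitions} fixes notation. Section~\ref{sec:relations} rewrites the double ramification relations in terms of Gaussian integrals. Section~\ref{sec:potentials} contains the computations with the two families, and Section~\ref{sec:range} deduces the theorems and their corollaries.

\section{Definitions}
\label{sec:definitions}

Chow rings have rational coefficients. Fix $g\geq2$. Let $\mathcal C\to\M_{g,1}$ be the universal smooth curve and let $K$ be its relative canonical class. The class $\kappa_j$ is the pushforward of $K^{j+1}$. It is pulled back from $\M_g$, and $\kappa_0=2g-2$. We write $R^*\subset\CH^*(\M_{g,1})$ for the subring generated by $\psi$ and the $\kappa_j$.

\begin{remark}
\label{rem:AC}
The Arbarello--Cornalba convention replaces $\kappa_d$ by $\kappa_d+\psi^d$. Theorem~\ref{inthm:order} is the same in both conventions, because $2d+2-g\leq d$.
\end{remark}

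We write $(a)_n=a(a+1)\cdots(a+n-1)$. The symbol $[t^k]$ extracts a coefficient, and $[\,\cdot\,]_d$ extracts the part of codimension $d$. Let $\Lambda$ be a $\Q$-algebra.

\begin{definition}
For $f=\sum_{j\geq0}f_jt^j\in\Lambda[[t]]$ put $\{f\}=\sum f_j\kappa_j$. If $\Psi\in\Lambda[[t]]$ and $\Psi(0)-1$ is nilpotent, put
\[
e(\Psi)=\exp(-\{\log\Psi\}),\qquad e_d(\Psi)=[e(\Psi)]_d .
\]
\end{definition}

\begin{definition}
Let $\langle\,\cdot\,\rangle_t$ be the Gaussian mean of variance $t$ in the variable $y$. Thus $\langle y^{2p}\rangle_t=(2p-1)!!\,t^p$, and odd powers have mean zero. A \emph{potential} is a series $W=\half vy^2+O(y^3)\in\Lambda[[y]]$ with $v$ a unit. For $h\in\Lambda[[y]]$ put
\[
I_W[h](t)=\Big\langle h(y)\exp\big(-(W-\half vy^2)/t\big)\Big\rangle_{t/v},\qquad \Psi_W=I_W[1].
\]
\end{definition}

The series $I_W[h]=h(0)+O(t)$ lies in $\Lambda[[t]]$. It is the normalised Laplace expansion of $\int he^{-W/t}dy$ at the critical point $0$. We use three standard rules for such expansions.

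\begin{enumerate}
\item[(G1)] Integration by parts: $I_W[W'h]=t\,I_W[h']$.
\item[(G2)] Change of variable: if $y(\varphi)$ is an invertible series with $y(0)=0$, then $I_W[h]=I_{W\circ y}[(h\circ y)\,y'/y'(0)]$.
\item[(G3)] Translation: let $u$ be a polynomial with nilpotent coefficients. Define $z=z(x)$ by $z+u'(z)=x$, and put $S=\half(z-x)^2+u(z)$. Let $W_z$ be the potential with $W_z''(y)=1+u''(z+y)$. For every polynomial $h$,
\[
\big\langle h(x+y)e^{-u(x+y)/t}\big\rangle_t=e^{-S/t}\,(1+u''(z))^{-1/2}\,I_{W_z}[h(z+y)](t).
\]
\end{enumerate}

\begin{definition}
\label{def:operators}
Let $\mathcal A=\Q[v^{\pm1},v',v'',\dots]$, where $v^{(j)}$ has \emph{degree} $1$ and \emph{weight} $j$. We evaluate elements of $\mathcal A$ on a potential by setting $v(y)=W''(y)$. Define differential operators $D_k$ with coefficients in $\mathcal A$ by
\[
\Psi_W(t)\,I_W[h](-t)=\sum_{k\geq0}t^k\,(D_kh)(0).
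\]
\end{definition}

We have $D_0=1$. Rescaling $W$ and $y$ shows that $D_k$ lowers the degree by $k$ and raises the weight by $2k$. For the same reason, $e_d(\Psi_W)$ is the value at $y=0$ of an element $\mathbf e_d\in R^d\otimes\mathcal A$ of degree $-d$ and weight $2d$.

\section{The double ramification relations on smooth curves}
\label{sec:relations}

Let $\pi_n\colon\mathcal C^n\to\M_{g,1}$ be the $n$-fold fibre power. Number the points $0,1,\dots,n$, where $0$ is the marking. Write $K_i$ for the cotangent classes, so that $K_0=\psi$, and write $\Delta_S$ for the locus where the points of $S$ coincide. Put
\[
\Theta(a_0,\dots,a_n)=\half\sum_ia_i^2K_i-\sum_{i<j}a_ia_j\Delta_{ij}.
\]
For integers $a_i$ with sum zero, $\Theta$ is the pullback of the symmetric rigidified theta class of the universal Jacobian along the Abel--Jacobi section, and $\Theta^g/g!$ is the double ramification cycle \cite{Hain,GZ}. The $(g+1)$-st power of this theta class vanishes \cite{DM}. Hence
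\begin{equation}
\label{eq:DR}
\Theta(-a_1-\dots-a_n,a_1,\dots,a_n)^j=0\qquad\text{for }j>g,
\end{equation}
as a polynomial in $a_1,\dots,a_n$ with coefficients in $\CH^j(\mathcal C^n)$. We will use these relations in the following form.

\begin{proposition}
\label{prop:master}
There are \emph{polynomials} $P_d\in R^d\otimes\Q[v,v',v'',\dots]$, of degree $g-d$ and weight $2d$, such that for every potential $W$ the sum $P=\sum_dP_d$ satisfies
\begin{equation}
\label{eq:master}
v(0)^g\,e(\Psi_W)=\Psi_W(\psi)\,I_W[P](-\psi).
\end{equation}
\end{proposition}

\begin{proof}
As $D_0=1$, the equations
\begin{equation}
\label{eq:recursion}
v^g\mathbf e_d=\sum_{k=0}^d\psi^kD_kP_{d-k}
\end{equation}
define elements $P_d\in R^d\otimes\mathcal A$ of degree $g-d$ and weight $2d$ that satisfy \eqref{eq:master}. We must show that they contain no negative powers of $v$.

For a finite set $S$, define $c_S(t)$ recursively by
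\[
\exp\Big(\tfrac t2\big(\textstyle\sum_{i\in S}a_i\big)^2\Big)=\sum_{\text{partitions of }S}\ \prod_{\text{blocks }B}c_B(t).
\]
Write $e^{-a_ia_j\Delta_{ij}}=1+(e^{-a_ia_j\Delta_{ij}}-1)$ and expand $e^\Theta$ as a sum over graphs. The product of the diagonals along a connected multigraph on $S$ with $m$ edges is $\Delta_S(-K_S)^{m-|S|+1}$, where $K_S$ is the cotangent class at the common point. The same expansion with each $\Delta_{ij}$ replaced by $-t$ and each $K_i$ by $t$ computes $c_S(t)$. Therefore $t^{|S|-1}$ divides $c_S(t)$, and for independent $a_0,\dots,a_n$ we have
\begin{equation}
\label{eq:cluster}
e^\Theta=\sum_{\text{partitions of }\{0,\dots,n\}}\ \prod_{\text{blocks }S}\Delta_S\,(-K_S)^{1-|S|}c_S(K_S).
\end{equation}

Let $u$ be a polynomial with nilpotent coefficients. For $i\geq1$ let $a_i$ act as $\partial/\partial x_i$ on $u(x_1)\cdots u(x_n)$, and then set all $x_i=x$. We apply this to $\sum_n\pi_{n*}e^\Theta/n!$. Put $Z(t,x)=\langle e^{-u(x+y)/t}\rangle_t$. Since $e^{t\partial_x^2/2}u(x)^n=\langle u(x+y)^n\rangle_t$, the exponential formula shows that a block not containing $0$ has generating series
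\[
-t\log Z(t,x)=S+\tfrac t2\log v(z)-t\log\Psi_{W_z}(t),\qquad v=1+u'',
\]
in the notation of (G3), with $t$ standing for its cotangent class. Pushing forward sends $t^{j+1}$ to $\kappa_j$ and $1$ to $0$. So all these blocks together contribute
\[
E(x)=v(z)^{g-1}e(\Psi_{W_z}).
\]
The block containing $0$ contributes $\langle e^{a_0y}e^{-u(x+y)/t}\rangle_t/Z(t,x)$. This is a power series in $t$, to be evaluated at $t=\psi$. We keep $t$ as a variable for the moment.

Setting $a_0=-a_1-\dots-a_n$ makes $a_0$ act as $-\partial_x$ on the whole product, so that $e^{a_0y}$ replaces $x$ by $x-y$. The result is
\[
\mathcal P(t,x)=e^{-u(x)/t}\,e^{t\partial_x^2/2}\big(E(x)/Z(t,x)\big).
\]
We solve for $E$ and apply (G3) with $t$ and with $-t$:
\begin{align*}
E(x)&=Z(t,x)\,\big\langle\mathcal P(t,x+y)\,e^{u(x+y)/t}\big\rangle_{-t}\\
&=v(z)^{-1}\,\Psi_{W_z}(t)\,I_{W_z}[\mathcal P(t,z+y)](-t).
\end{align*}
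Now put $t=\psi$. The substitution $x\mapsto z$ is invertible, so the classes $[\mathcal P(\psi,z)]_d$ satisfy \eqref{eq:recursion} for $v=1+u''$. They are therefore the values of the $P_d$ at $v=1+u''$.

The part of $[\mathcal P(\psi,z)]_d$ of degree $n$ in $u$ comes from $\pi_{n*}\Theta^{d+n}$, which vanishes for $n>g-d$ by \eqref{eq:DR}. As $u$ is arbitrary, the expansion of $P_d$ in powers of $v-1,v',v'',\dots$ terminates. Hence $P_d$ is a polynomial.
\end{proof}

\section{Two families of potentials}
\label{sec:potentials}

In Section~\ref{subsec:divisible} a deformation of the quadratic potential gives the divisibility of $\kappa_d$. In Section~\ref{subsec:killed} an even quartic potential gives explicit classes killed by powers of $\psi$. In Section~\ref{subsec:pairing} we pair those classes with $\kappa_d$.

\subsection{Divisibility}
\label{subsec:divisible}

\begin{proposition}
\label{prop:divisible}
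Let $1\leq i\leq d$ and $g=2d+1-i$. Then $\kappa_d\in\psi^iR^{d-i}$.
\end{proposition}

The proof uses one determinant. For positive integers $q\leq p$ define the ballot number
\[
b(q,p)=\frac q{2p-q}\binom{2p-q}{p},
\]
and put $b(q,p)=0$ for $q>p$.

\begin{lemma}
\label{lem:ballot}
For integers $q_0\geq n\geq1$ and $\ell\geq0$, the matrix $\big(b(q_0+r,q_0+\ell+r')\big)_{0\leq r,r'<n}$ is invertible.
\end{lemma}

\begin{proof}
The number $b(q,p)$ counts paths from $(q,0)$ to $(p,p)$, with unit steps north and east, that meet the diagonal only at their endpoint. By planarity, disjoint paths join the starting points to the endpoints in order. By the Lindstr\"om--Gessel--Viennot lemma \cite{GV}, the determinant counts the families of disjoint paths. One such family exists: path $r$ goes north to height $n-1-r$, then $\ell$ steps east, then north to the diagonal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:divisible}]
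Put $y=\varphi+\half\varphi^2$ and $\rho=1+\varphi=\sqrt{1+2y}$. Over $\Lambda=\Q[\delta,(1+\delta)^{-1}]$ consider the potential
\[
W=\half y^2+\half\delta\varphi^2=\half(1+\delta)\varphi^2+\half\varphi^3+\tfrac18\varphi^4 .
\]
Its second derivative in $y$ is $v(y)=1+\delta\rho^{-3}$. Since $d\rho/dy=1/\rho$ and $P_n$ is a polynomial of weight $2n$, its value on $W$ has the form
\begin{equation}
\label{eq:Pn}
P_n=\sum_{j\geq1}p_{n,j}\,\delta^j\rho^{-3j-4n}\qquad(n\geq1),
\end{equation}
a finite sum with $p_{n,j}\in R^n$.

We will compare the two sides of \eqref{eq:master} as $\delta\to\infty$. Compute $I_W[h]$ in the coordinate $\varphi$ using (G2), with $dy=(1+\varphi)d\varphi$. A term of order $t^k$ that uses $\varphi^3$ exactly $n_3$ times and $\varphi^4$ exactly $n_4$ times is a multiple of $(1+\delta)^{-k-n_3-n_4}$. For $h=1$, suppose it takes $\varphi^\epsilon$ from the factor $1+\varphi$. Then $k=n_4+(n_3+\epsilon)/2$. Parity forces $n_3\geq\epsilon$, so $n_3+n_4\geq k$. Thus
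\begin{equation}
\label{eq:decay}
[t^k]\Psi_W=O(\delta^{-2k}),\qquad e_n(\Psi_W)=O(\delta^{-2n}).
\end{equation}
For $h=\rho^{-N}$ the leading term has $n_3=n_4=0$. Together with \eqref{eq:decay} this gives
\begin{equation}
\label{eq:leading}
(D_k\rho^{-N})(0)=\big(-\half\big)^k\,\frac{(N-1)_{2k}}{k!}\,\delta^{-k}+O(\delta^{-k-1}).
\end{equation}

Let $F\colon R^d\to\Q$ be a linear form vanishing on $\psi^iR^{d-i}$. We must show that $F(\kappa_d)=0$. For $0\leq l<i$ and $j\geq1$ put $x_{l,j}=F(\psi^lp_{d-l,j})$. For $0\leq a<i$, multiply the codimension $d-a$ part of \eqref{eq:master} by $\psi^a$ and apply $F$. This gives
\begin{equation}
\label{eq:system}
(1+\delta)^gF\big(\psi^ae_{d-a}(\Psi_W)\big)=\sum_{l=a}^{i-1}\sum_{j\geq1}x_{l,j}\,\delta^j\,\big(D_{l-a}\rho^{-3j-4(d-l)}\big)(0).
\end{equation}
By \eqref{eq:decay} the left side is $O(\delta^{1-i+2a})$.

We claim that all $x_{l,j}$ vanish. If not, let $s$ be the maximum of $j-l$ over the nonzero ones. Then $s\geq2-i$. Put $L=3s+4d-1$, and set $x_{l,j}=0$ for $j\leq0$. When $a\leq s+i-2$, the coefficient of $\delta^{s+a}$ on the left of \eqref{eq:system} is zero. By \eqref{eq:leading} we obtain
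\begin{equation}
\label{eq:top}
\sum_{l=a}^{i-1}\big(-\half\big)^{l-a}\,\frac{(L-l)_{2(l-a)}}{(l-a)!}\,x_{l,s+l}=0,\qquad 0\leq a\leq\min(i-1,\,s+i-2).
\end{equation}

If $s\geq1$, this is a unitriangular system in $i$ unknowns. If $s\leq0$, put $n=s+i-1\geq1$. There are then $n$ equations, and $n$ unknowns indexed by $1-s\leq l\leq i-1$. With $q=L-l$ and $p=L-a$ we have
\[
\frac{(q)_{2(p-q)}}{(p-q)!}=\frac{p!}{q!}\,b(q,p).
\]
Up to reordering and rescaling rows and columns, the matrix of \eqref{eq:top} is therefore that of Lemma~\ref{lem:ballot}, with $q_0=3s+4d-i$ and $\ell=1-s$. The lemma applies because
\[
q_0-n=2s+4d-2i+1\geq4(d-i)+5>0 .
\]
In both cases all $x_{l,s+l}$ vanish. This contradicts the choice of $s$ and proves the claim.

Now \eqref{eq:system} with $a=0$ gives $F(e_d(\Psi_W))=0$ identically in $\delta$. We expand at $\delta=0$. Since $\half\varphi^2=1+y-\sqrt{1+2y}$, we have
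\[
\Psi_W\equiv1-\frac\delta t\big\langle\half\varphi^2-\half y^2\big\rangle_t\equiv1+\delta\sum_{k\geq1}(2k+1)!!\,2^{2k+2}\binom{1/2}{2k+2}t^k\pmod{\delta^2}.
\]
So the coefficient of $\delta$ in $e_d(\Psi_W)$ is a nonzero multiple of $\kappa_d$, and $F(\kappa_d)=0$.
\end{proof}

\subsection{\texorpdfstring{Classes killed by powers of $\psi$}{Classes killed by powers of psi}}
\label{subsec:killed}

\begin{definition}
For $k,m\geq0$ put
\[
\Phi_k(t)=\sum_{n\geq0}\frac{(1/2)_{2n+k}}{n!}\,t^n,\qquad
w_{m,k}=\left[e(\Phi_0)\,\frac{\Phi_k(\psi)}{\Phi_0(\psi)}\right]_m\in R^m .
\]
\end{definition}

\begin{proposition}
\label{prop:killed}
If $2m+k\geq g$, then $\psi^kw_{m,k}=0$.
\end{proposition}

\begin{proof}
Put $A(x)=\Phi_0(x)$ and $B(x)=4x\Phi_1(x)-\Phi_0(x)$. Comparing coefficients gives
\[
8x^2A'=A+B-2xA,\qquad 8x^2B'=A+B+2xB .
\]
It follows that $A(x)B(-x)+A(-x)B(x)$ has derivative zero. Hence
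\begin{equation}
\label{eq:wronskian}
A(x)B(-x)+A(-x)B(x)=-2 .
\end{equation}

Consider the function $cy^2-y^4$. Its critical points $0$ and $\sqrt{c/2}$ define two potentials, with $v(0)=2c$ and $v(0)=-4c$. Denote their Laplace expansions by $I$ and $I^*$. Put $T=y^2$ and $U=4T-c$. From the definition,
\[
I[T^k]=(t/c)^k\,\Phi_k(t/c^2),\qquad I[1]=A(t/c^2),\qquad I[U]=c\,B(t/c^2).
\]
At the second critical point use the coordinate $\sigma=T-c/2$. In this coordinate the potential is $-\sigma^2$, and $dy$ is proportional to $(1+2\sigma/c)^{-1/2}d\sigma$. By (G2),
\[
I^*[1]=\sum_n\frac{(1/2)_{2n}}{n!}\Big(\frac{-t}{c^2}\Big)^n,\qquad
I^*[T]=\frac c2\sum_n\frac{(-1/2)_{2n}}{n!}\Big(\frac{-t}{c^2}\Big)^n .
\]
Since $(-1/2)_{2n}=(1/2)_{2n}-2n\,(1/2)_{2n-1}$ for $n\geq1$, this says
\[
I^*[1]=A(-t/c^2),\qquad I^*[U]=-c\,B(-t/c^2).
\]

By (G1), both $I$ and $I^*$ vanish on $\big(2cT-4T^2-(2j+1)t\big)T^j$ for all $j\geq0$. So every $h\in\Q[c,T]$ can be replaced by a $\Q[c,t]$-linear combination of $1$ and $U$, and the same combination works for $I$ and $I^*$.

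The value of $P$ at $v(y)=2c-12y^2$ lies in $R^*[c,T]$, because $P$ is a polynomial of even weight. Apply \eqref{eq:master} at both critical points. Write $x=\psi/c^2$ and $e=e(A(t/c^2))$, and let a bar denote multiplication by $(-1)^j$ in codimension $j$. We find $\alpha,\beta\in R^*[c]$ with
\begin{align*}
(2c)^g\,e/A(x)&=\alpha\,A(-x)+\beta c\,B(-x),\\
(-4c)^g\,\bar e/A(-x)&=\alpha\,A(x)-\beta c\,B(x).
\end{align*}
Put $f=eB(x)/A(x)$. Solving with \eqref{eq:wronskian} gives
\[
(2c)^g\big(e-(-2)^g\bar e\big)=-2c\beta,\qquad (2c)^g\big(f+(-2)^g\bar f\big)=-2\alpha .
\]
In each codimension the bar is a sign, and $1\pm2^g\neq0$. Hence $c^{g-1}e$ and $c^gf$ are polynomials in $c$. In other words,
\[
c^{g-1}\,e\,\frac{I[h](\psi)}{I[1](\psi)}\in R^*[c]
\]
for $h=1$ and $h=U$, and therefore for every $h\in\Q[c,T]$. For $h=T^k$ the codimension $m+k$ part is $c^{g-1-2m-k}\psi^kw_{m,k}$. It must vanish when the exponent of $c$ is negative.
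\end{proof}

\subsection{\texorpdfstring{The pairing with $\kappa_d$}{The pairing with kappa}}
\label{subsec:pairing}

Let $g\geq3$. The class $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\Mbar_g$. Integration against it therefore defines a linear form $\varepsilon\colon\CH^{g-2}(\M_g)\to\Q$, which we extend by zero to the other codimensions. Let $\pi\colon\M_{g,1}\to\M_g$ be the forgetful map.

\begin{proposition}
\label{prop:pairing}
Let $d+2\leq g\leq2d+1$, and put $m=g-1-d$ and $k=2d+2-g$. Then $\varepsilon(\kappa_d\cdot\pi_*w_{m,k})\neq0$.
\end{proposition}

We use Faber's intersection number formula, conjectured in \cite{Faber} and proved in \cite{GP,Givental}; see \cite{BS} for a proof using double ramification cycles. There is a constant $C_g\neq0$ such that, for all $j_1,\dots,j_n\geq0$ with sum $g-2$,
\begin{equation}
\label{eq:faber}
\varepsilon\Big(\sum_{\tau\in S_n}\ \prod_{\text{cycles }\gamma\text{ of }\tau}\kappa_{\sum_{i\in\gamma}j_i}\Big)=C_g\,\frac{(2g-3+n)!}{\prod_i(2j_i+1)!!}.
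\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:pairing}]
Note that $m,k\geq1$ and $d=m+k-1$. Put $N=2g-2$. For a Laurent series $f=\sum f_jt^j$ define
\[
\widehat f(u)=\sum_jf_j\,\frac{\Gamma(3/2)}{\Gamma(j+3/2)}\,u^{j+1/2}.
\]
Dividing $f$ by $t$ corresponds to differentiating $\widehat f$.

\emph{Step 1: reduction to a residue.} Multiply \eqref{eq:faber} by $f_{j_1}\cdots f_{j_n}/n!$ and sum over $n$ and the $j_i$. The left side becomes $\varepsilon(e(1-f))$. On the right, use $(2j+1)!!=2^j\Gamma(j+3/2)/\Gamma(3/2)$ and the binomial series. We get
\[
\varepsilon(e(\Psi))=C\,\Res\,\widehat\Psi^{-N}du
\]
whenever $\Psi(0)-1$ is nilpotent, where $C\neq0$ depends only on $g$.

Put $\Pi=\widehat{\Phi_0}$. Take $\Psi=\Phi_0-\eta_1f_1-\eta_2f_2$ with $\eta_1^2=\eta_2^2=0$. The coefficients of $\eta_1$ and $\eta_1\eta_2$ give
\begin{align*}
\varepsilon\big(e(\Phi_0)\{f_1/\Phi_0\}\big)&=CN\Res\,\widehat{f_1}\,\Pi^{-N-1}du,\\
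\varepsilon\Big(e(\Phi_0)\big(\{f_1/\Phi_0\}\{f_2/\Phi_0\}+\{f_1f_2/\Phi_0^2\}\big)\Big)&=CN(N+1)\Res\,\widehat{f_1}\widehat{f_2}\,\Pi^{-N-2}du .
\end{align*}
With $f_2=t^d\Phi_0$ it follows that $\varepsilon\big(\kappa_d\,e(\Phi_0)\{f/\Phi_0\}\big)=CN\,Q(f)$, where
\begin{equation}
\label{eq:Q}
Q(f)=(N+1)\Res\,\widehat f\;\widehat{t^d\Phi_0}\;\Pi^{-N-2}du-\Res\,\widehat{t^df}\;\Pi^{-N-1}du .
\end{equation}

Since $\pi_*\psi^{j+1}=\kappa_j$ and $\pi_*1=0$, we have
\[
\pi_*w_{m,k}=\big[e(\Phi_0)\{f/\Phi_0\}\big]_{m-1}\qquad\text{for }f=\big(\Phi_k-\Phi_k(0)\Phi_0\big)/t .
\]
Formula \eqref{eq:Q} makes sense for Laurent series. The number $Q(\Phi_0/t)$ is the residue of $-d\big(\widehat{t^d\Phi_0}\,\Pi^{-N-1}\big)$, so it is zero. It remains to show that $Q(\Phi_k/t)\neq0$.

\emph{Step 2: the second residue vanishes.} Let $u=T-T^2$. We have
\[
\widehat{t^j\Phi_k}=\frac12\sum_{n\geq0}\frac{\Gamma(2n+k+\half)}{n!}\,\frac{u^{n+j+1/2}}{\Gamma(n+j+\frac32)},
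\]
and in particular $\Pi=T^{1/2}$ by Lagrange inversion. For $a,b\in\half+\Z$, integration by parts gives
\begin{equation}
\label{eq:residue}
\Res\,\frac{u^b}{\Gamma(b+1)}\,T^{-a}du=\frac{(-1)^r\,a}{r!\,\Gamma(b+2-r)},\qquad r=a-b-1,
\end{equation}
where the right side is read as $0$ for $r<0$. In the second residue of $Q(\Phi_k/t)$ we have $a=g-\half$ and $b=n+d-\half$. Then $r=m-n$ and $b+2-r=2n+k+\half$. The Gamma factors cancel, and we are left with a multiple of
\[
\sum_{n=0}^m\frac{(-1)^{m-n}}{n!\,(m-n)!}=0 .
\]

\emph{Step 3: the first residue is positive.} The series $\widehat{t^d\Phi_0}$ is the $d$-fold primitive of $\Pi$ with respect to $u$. Since $u(T)-u(xT)=T(1-x)(1-(1+x)T)$, Cauchy's formula for repeated integrals gives
\begin{equation}
\label{eq:primitive}
\widehat{t^d\Phi_0}\;\Pi^{-N-2}=\frac{T^{-m-1/2}}{2\,d!}\int_0^1x^{-1/2}(1-x)^d\big(1-(1+x)T\big)^d\,dx .
\end{equation}
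Put $J_j=\Res\,\widehat{\Phi_k/t}\;T^{-j-1/2}du$. By \eqref{eq:residue} this vanishes for $j<0$, and for $j\geq0$ we have
\begin{align*}
J_j&=\frac{j+\half}2\sum_{n=0}^j\frac{(-1)^{j-n}}{n!\,(j-n)!}\,\frac{\Gamma(2n+k+\half)}{\Gamma(2n-j+\frac32)}\\
&=\frac{j+\half}{2\,j!}\,\Big(\frac d{dz}\Big)^{k+j-1}\Big(z^{k-1/2}(z^2-1)^j\Big)\Big|_{z=1}\\
&=\frac{(j+\half)\,(k+j-1)!}{2\,j!}\,[h^{k-1}]\,(1+h)^{k-1/2}(2+h)^j .
\end{align*}
Expand $(1-(1+x)T)^d$ in \eqref{eq:primitive}. The term $T^p$ contributes $J_j$ with $j=m-p$. As $d-p=k+j-1$, we have $\binom dp(k+j-1)!=d!/p!$. The resulting sum is
\[
\sum_{j+p=m}\big(j+\half\big)\frac{(2+h)^j(-1-x)^p}{j!\,p!}=\frac{G(x,h)}{m!},
\]
where
\[
G(x,h)=\half(1-x+h)^m+m(2+h)(1-x+h)^{m-1}.
\]
Altogether,
\begin{equation}
\label{eq:positive}
Q(\Phi_k/t)=\frac{2g-1}{4\,m!}\int_0^1x^{-1/2}(1-x)^d\;[h^{k-1}]\Big((1+h)^{k-1/2}\,G(x,h)\Big)\,dx .
\end{equation}
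The coefficients of $(1+h)^{k-1/2}$ up to $h^{k-1}$ are positive. For $0<x<1$, the polynomial $G(x,h)$ in $h$ has nonnegative coefficients and positive constant term. Hence $Q(\Phi_k/t)>0$.
\end{proof}

\begin{remark}
For $(g,d)=(4,2)$ we have $w_{1,2}=6\psi-\frac9{16}\kappa_1$. The relation $\psi^2w_{1,2}=0$ pushes forward to the known relation $3\kappa_1^2=32\kappa_2$ on $\M_4$. Also $\pi_*w_{1,2}=36$ and $\varepsilon(\kappa_2)=\frac4{15}CN$, in agreement with the value $48/5$ given by \eqref{eq:positive}.
\end{remark}

\section{The exact range of the kappa classes}
\label{sec:range}

\begin{theorem}
\label{thm:order}
Let $d+2\leq g\leq2d+1$. Then $\kappa_d\in\psi^{2d+1-g}R^*$, and the cohomology class of $\kappa_d$ does not lie in $\psi^{2d+2-g}H^*(\M_{g,1};\Q)$.
\end{theorem}

\begin{proof}
The first statement is empty for $g=2d+1$, and otherwise it is Proposition~\ref{prop:divisible}.

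For the second, put $m=g-1-d$ and $k=2d+2-g$, so that $2m+k=g$. Suppose that $\psi^k$ divides $\kappa_d$ in cohomology. By Proposition~\ref{prop:killed} the product $\kappa_dw_{m,k}$ is zero in cohomology. As $\pi$ is proper, $\kappa_d\cdot\pi_*w_{m,k}$ is zero in $H^{2g-4}(\M_g;\Q)$. A cohomology class on $\Mbar_g$ that vanishes on $\M_g$ is a sum of pushforwards along the gluing maps \cite[Corollaire~8.2.8]{Deligne}, so its product with $\lambda_g\lambda_{g-1}$ is zero. Thus $\varepsilon(\kappa_d\cdot\pi_*w_{m,k})=0$, which contradicts Proposition~\ref{prop:pairing}.
\end{proof}

\begin{theorem}
\label{thm:range}
Let $d,g\geq1$. The class $\kappa_d\in H^{2d}(\Gamma_g^1;\Q)$ is nonzero if and only if $g\geq2d+1$.
\end{theorem}

\begin{proof}
The group $\Gamma_1^1$ is the braid group on three strands, which has no rational cohomology above degree $1$. For $2\leq g\leq d+1$ the class $\kappa_d$ vanishes on $\M_g$ by \cite{Looijenga}.

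The kernel of $H^*(\M_{g,1};\Q)\to H^*(\Gamma_g^1;\Q)$ is the ideal generated by $\psi$. So Theorem~\ref{thm:order} gives $\kappa_d=0$ for $d+2\leq g\leq2d$, and $\kappa_d\neq0$ for $g=2d+1$. For larger $g$, restrict to the subgroup $\Gamma_{2d+1}^1\subset\Gamma_g^1$.
\end{proof}

\begin{corollary}
\label{cor:independent}
The monomials $\kappa_{d_1}\cdots\kappa_{d_\ell}$ with $d_1\geq\dots\geq d_\ell\geq1$ and $\sum_j(2d_j+1)\leq g$ are linearly independent in $H^*(\Gamma_g^1;\Q)$.
\end{corollary}

\begin{proof}
Choose $z_d\in H_{2d}(\Gamma_{2d+1}^1;\Q)$ with $\langle\kappa_d,z_d\rangle=1$. For a partition $\mu=(d_1,\dots,d_\ell)$ as in the statement, disjoint subsurfaces give a homomorphism $\prod_j\Gamma_{2d_j+1}^1\to\Gamma_g^1$. Let $z_\mu$ be the image of $z_{d_1}\times\dots\times z_{d_\ell}$. Each $\kappa_i$ with $i\geq1$ pulls back to the sum of the classes $\kappa_i$ of the factors. Hence the monomial $\kappa_\nu$ vanishes on $z_\mu$ unless $\nu$ refines $\mu$, and $\langle\kappa_\mu,z_\mu\rangle=|\mathrm{Aut}(\mu)|$. The pairing matrix is triangular with nonzero diagonal.
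\end{proof}

We end with the application that led to Pixton's question. The deduction is the one in \cite[Section~3]{Pixton25}. Let $\xi_h\colon\Mbar_{h,1}\times\Mbar_{g-h,1}\to\Mbar_g$ denote the gluing maps.

\begin{corollary}
\label{cor:boundary}
Let $g=2m+1\geq3$. There are tautological classes $A_h$ of codimension $m-1$ on $\Mbar_{h,1}\times\Mbar_{g-h,1}$ such that
\[
\lambda_g\lambda_{g-2}\Big(\kappa_m+\sum_{h=1}^m\xi_{h*}A_h\Big)\in\CH^*(\Mbar_g)
\]
pulls back to zero along the gluing map of every boundary divisor.
\end{corollary}

\begin{proof}
The class $\lambda_g$ vanishes on the non-separating divisor. The pullback $\xi_h^*(\lambda_g\lambda_{g-2})$ equals $\lambda_h\lambda_{h-1}\otimes\lambda_{g-h}\lambda_{g-h-1}$, which vanishes on the boundary of the product. It therefore suffices to solve
\[
\xi_h^*\kappa_m=(\psi_1+\psi_2)A_h\qquad\text{on }\M_{h,1}\times\M_{g-h,1}.
\]
Tautological classes on $\M_{h,1}$ vanish in codimension at least $h$ \cite{Looijenga}. So $\psi_1^h=0$, and $\xi_h^*\kappa_m$ is the class $\kappa_m+\psi_2^m$ of the second factor. This class is divisible by $\psi_2^h$, by Proposition~\ref{prop:divisible}. Finally, $\psi_2^h=\psi_2^h-(-\psi_1)^h$ is divisible by $\psi_1+\psi_2$.
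\end{proof}

\begin{thebibliography}{99}

\bibitem{Boldsen} S.~K.~Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012).

\bibitem{BS} A.~Buryak and S.~Shadrin, \emph{A new proof of Faber's intersection number conjecture}, Adv. Math. 228 (2011).

\bibitem{CJ} E.~Clader and F.~Janda, \emph{Pixton's double ramification cycle relations}, Geom. Topol. 22 (2018).

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{DM} C.~Deninger and J.~Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991).

\bibitem{Faber} C.~Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, in Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem{GV} I.~Gessel and G.~Viennot, \emph{Binomial determinants, paths, and hook length formulae}, Adv. Math. 58 (1985).

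\bibitem{GP} E.~Getzler and R.~Pandharipande, \emph{Virasoro constraints and the Chern classes of the Hodge bundle}, Nuclear Phys. B 530 (1998).

\bibitem{Givental} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem{GZ} S.~Grushevsky and D.~Zakharov, \emph{The double ramification cycle and the theta divisor}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem{Hain} R.~Hain, \emph{Normal functions and the geometry of moduli spaces of curves}, in Handbook of moduli, Vol.~I, International Press, 2013.

\bibitem{Harer} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem{Kong} B.~Kong, \emph{A candidate for a new tautological relation on $\Mbar_{4,27}$ in Chow}, arXiv:2612.25496.

\bibitem{Looijenga} E.~Looijenga, \emph{On the tautological ring of $\M_g$}, Invent. Math. 121 (1995).

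\bibitem{Miller} E.~Y.~Miller, \emph{The homology of the mapping class group}, J. Differential Geom. 24 (1986).

\bibitem{Morita87} S.~Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\bibitem{Morita89} S.~Morita, \emph{Families of Jacobian manifolds and characteristic classes of surface bundles II}, Math. Proc. Cambridge Philos. Soc. 105 (1989).

\bibitem{PP} R.~Pandharipande and A.~Pixton, \emph{Relations in the tautological ring of the moduli space of curves}, arXiv:1301.4561.

\bibitem{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Tautological relations via $r$-spin structures}, J. Algebraic Geom. 28 (2019).

\bibitem{PixtonDR} A.~Pixton, \emph{DR cycle polynomiality and related results}, preprint, 2023.

\bibitem{Pixton25} A.~Pixton, \emph{The tautological ring of $\M_{25}$ is not Gorenstein}, arXiv:2609.15949.

\bibitem{Polishchuk} A.~Polishchuk, \emph{Lie symmetries of the Chow group of a Jacobian and the tautological subring}, J. Algebraic Geom. 16 (2007).

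\bibitem{RW} O.~Randal-Williams, \emph{Relations among tautological classes revisited}, Adv. Math. 231 (2012).

\bibitem{Spelier} P.~Spelier, \emph{Polynomiality of the double ramification cycle}, arXiv preprint, 2024.

\bibitem{Yin} Q.~Yin, \emph{Cycles on curves and Jacobians: a tale of two tautological rings}, Algebr. Geom. 3 (2016).

\end{thebibliography}

\end{document}
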